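\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Par}{\mathsf{P}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Id}{\operatorname{Id}}

\newtheorem{teo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{hyp}{Assumption}
\newtheorem{rem}{Remark}
\newtheorem{prob}{Problem}

\begin{document}

\title[Price formation and spin-glass phase transitions]{A price-formation approach to phase transitions in the Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the zero-field free energy of the Sherrington--Kirkpatrick model is real analytic in the inverse temperature throughout the spin-glass phase. Thus, $\beta=1$ is its only singular point. We also prove that, for every $\beta>1$, the free energy has the predicted $|h|^{10/3}$ singularity in the external field. Both results use Lopatto's description of the support of the Parisi measure. For all Ising mixed $p$-spin models, we show that the Parisi measure has an analytic density inside its support. The free energy is analytic wherever this measure keeps a fixed finite shape. The proofs treat the Parisi measure as a price determined by a balance condition.
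\end{abstract}
\maketitle

\section{Introduction}

Ising mean-field spin glasses are specified by a field $h\in\Rr$ and a \emph{mixture}, that is, a nonzero series $\xi(t)=\sum_{p\ge2}c_p^2t^p$ with radius of convergence larger than one. Let $H_N$ be the centered Gaussian process on $\{\pm1\}^N$ with covariance $N\xi(\sigma\cdot\sigma'/N)$. The free energy is
\[
F=\lim_{N\to\infty}\frac1N\,\Ee\log\sum_{\sigma}\exp\Big(H_N(\sigma)+h\sum_i\sigma_i\Big),
\]
and phase transitions are the parameters at which $F$ is not analytic. The Sherrington--Kirkpatrick (SK) model corresponds to $\xi(t)=\beta^2t^2/2$, and we then write $F(\beta,h)$. In Parisi's solution, $F(\beta,0)$ has no transition other than $\beta=1$, whereas $F(\beta,\cdot)$ contains a singular term of order $|h|^{10/3}$ when $\beta>1$; see \cite{Par,PT,CR}. This paper proves these two predictions.

For $\beta\le1$, one has $F(\beta,0)=\log2+\beta^2/4$ \cite{ALR}. In general, $F$ is given by the Parisi formula \cite{Tal1,Pan2}, a variational problem with a unique minimizer \cite{AC2}, the \emph{Parisi measure}. The free energy is differentiable in $\beta$ \cite{Tal2,Pan1}. It is convex in $\beta$ and concave in $\beta^2$ \cite{AC3}, so its derivative is locally Lipschitz. We know of no earlier proof that $F(\cdot,0)$ is even $C^2$ on $(1,\infty)$. A quadratic upper bound in $h$ appears in \cite{Pei}. As for the Parisi measure, Auffinger and Chen \cite{AC1} showed that it is $C^\infty$ inside its support. After the work of Zhou \cite{Zhou} near $\beta=1$, Lopatto \cite{Lop1} obtained the following result.
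\begin{itemize}
\item[(L)] For the SK model with $h=0$ and $\beta>1$, the support of the Parisi measure is an interval $[0,q_\beta]$ with $q_\beta>0$, and $q_\beta$ is an atom.
\end{itemize}
Related questions are studied in \cite{Chen} (zero temperature), \cite{Lop2} (nonzero field), and \cite{AL} (other mixtures). Statement (L) fixes the shape of the measure at each temperature, but does not say how it depends on the temperature.

To control this dependence, we borrow the method of Gomes and Sa\'ude \cite{GS} for price formation in mean-field games. Their price is the Lagrange multiplier of a balance condition between supply and demand. They differentiate this condition in time to get a fixed-point equation for the price, and they get uniqueness from a monotonicity inequality of Lasry--Lions type \cite{LL}. The Parisi problem has the same structure. For us, the price equation gives a Fredholm system, and monotonicity shows that its linearization has no kernel.

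It is convenient to use $s=\xi'(t)$ as time. The Parisi problem then reads as follows.

\begin{prob}\label{P}
Given $\xi$ and $h$, let $S=\xi'(1)$ and let $\theta:[0,S]\to[0,1]$ be the inverse of $\xi'$. Call $\gamma:[0,S]\to[0,1]$ admissible if it is nondecreasing and right-continuous, with $\gamma(S)=1$. Find an admissible $\gamma$ that minimizes
\[
\Par(\gamma)=\log2+\Phi(0,h)-\frac12\int_0^S\theta\gamma\,ds,
\]
where, with $\ell(x)=\log\cosh x$,
\begin{equation}\label{pde}
\Phi_s+\tfrac12\Phi_{xx}+\tfrac12\gamma(s)\Phi_x^2=0,\qquad \Phi(S,x)=\ell(x).
\end{equation}
\end{prob}

The Parisi formula states that $F=\min\Par$. The Parisi measure $\mu$ is defined from the minimizer by $\mu([0,t])=\gamma(\xi'(t))$. Our main result concerns the SK model.

\begin{teo}\label{T1}
For the SK model, the following hold.
\begin{itemize}
\item[(a)] The function $F(\cdot,0)$ is real analytic on $(1,\infty)$, and $\beta=1$ is its only singular point in $(0,\infty)$. The endpoint $q_\beta$ and its mass are real analytic in $\beta>1$. The density $\rho_\beta(t)$ of the Parisi measure is jointly real analytic for $\beta>1$ and $0<t<q_\beta$.
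\item[(b)] For each $\beta>1$, the limit $\rho_\beta(0)=\rho_\beta(0+)$ is positive and, as $h\to0$,
\[
F(\beta,h)=F(\beta,0)+\frac{h^2}{2\beta}-\frac{(3/2)^{5/3}\rho_\beta(0)^{1/3}}{10\,\beta^2}\,|h|^{10/3}+O(h^4).
\]
\end{itemize}
\end{teo}

Part (a) comes from a statement about arbitrary mixtures.

\begin{teo}\label{T2}
For every $\xi$ and $h$, the function $t\mapsto\mu([0,t])$ is real analytic in the interior of the support of $\mu$.

If a family $(\xi_\lambda,h_\lambda)$ satisfies Assumptions \ref{A1}--\ref{A3} of Section \ref{AS}, then the free energy, the endpoints of the components of the support, and the masses of the atoms are real analytic in $\lambda$. Moreover, $\mu_\lambda([0,t])$ is jointly real analytic on the set of $(\lambda,t)$ with $t$ interior to the support of $\mu_\lambda$.
\end{teo}

\begin{rem}
Theorem \ref{T1} relies on the preprint \cite{Lop1}, through (L) only. Theorem \ref{T2} is independent of it.
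\end{rem}

Section \ref{model} derives the price equation. In Section \ref{ana}, we prove that this equation depends analytically on the clock used to measure time. This gives the first part of Theorem \ref{T2} and lets us treat the endpoints of the support as unknowns. Section \ref{mono} contains the monotonicity argument and completes the proof of Theorem \ref{T2}. In Section \ref{SK}, we turn to the SK model, where the same inequality also yields the exponent $10/3$.

\section{The Parisi measure as a price}\label{model}

We shall perturb the minimizer outside the admissible set. So, for now, $\gamma$ is any real measurable function, and $K$ is a bound for $\|\gamma\|_\infty$, $S$, and $|h|$. Unless stated otherwise, the constants $c,C>0$ depend only on $K$ and on the number of derivatives involved. We write $\phi_k=\partial_x^k\Phi$ and denote by $p_s$ the centered Gaussian density of variance $s$. Given a Brownian motion $W$, we set
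\[
dX_s=\gamma(s)\phi_1(s,X_s)\,ds+dW_s,\qquad X_0=h,
\]
and $\Gg=\partial_s+\frac12\partial_x^2+\gamma\phi_1\partial_x$. Differentiating \eqref{pde} gives
\begin{equation}\label{gen}
\Gg\phi_1=0,\qquad \Gg\phi_2=-\gamma\phi_2^2,\qquad \Gg\phi_3=-3\gamma\phi_2\phi_3 .
\end{equation}
In general, $\Gg\phi_k$ is $\gamma$ times a polynomial in $\phi_2,\dots,\phi_k$. The next estimates are standard for admissible $\gamma$ \cite{AC1,JT1}. We recall the argument to show that it needs no sign or monotonicity.

\begin{pro}\label{basic}
Equation \eqref{pde} has a unique solution with $\phi_k$ bounded and continuous for all $k\ge1$. It is even in $x$ and satisfies
\[
|\phi_1|\le1,\qquad |\phi_k|+|\partial_s\phi_k|\le C\quad(k\ge1),\qquad \phi_2\ge c\cosh^{-2}x .
\]
If $\tilde\gamma$ is also bounded by $K$ and $\delta=\|\tilde\gamma-\gamma\|_{L^1}$, then
\[
\|\tilde\phi_k-\phi_k\|_\infty+\sup_s|\tilde X_s-X_s|\le C\delta\qquad(k\ge0).
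\]
\end{pro}
\begin{proof}
The equation for $\phi_1$ is
\begin{equation}\label{duh}
\phi_1(s)=p_{S-s}*\tanh+\frac12\int_s^S\gamma(r)\,p_{r-s}'*\phi_1(r)^2\,dr ,
\end{equation}
and $\|p_r'\|_{L^1}\le r^{-1/2}$. A contraction argument gives a unique bounded solution on a short interval, smooth in $x$. Since $\Gg\phi_1=0$, we have $|\phi_1|\le1$, so the solution is global. Differentiating \eqref{duh} and using the weakly singular Gronwall inequality, we bound each $\phi_k$ by induction. The equation then bounds $\partial_s\phi_k$, and evenness follows from uniqueness. By \eqref{gen},
\[
\phi_2(s,x)=\Ee\Big[e^{\int_s^S\gamma\phi_2\,dr}\cosh^{-2}X_S\,\Big|\,X_s=x\Big].
\]
This gives the lower bound, because $\cosh^{-2}(x+y)\ge e^{-2|y|}\cosh^{-2}x$.

Finally, $w=\tilde\Phi-\Phi$ vanishes at $s=S$ and solves
\[
w_s+\tfrac12w_{xx}+\tfrac12\tilde\gamma(\phi_1+\tilde\phi_1)w_x=-\tfrac12(\tilde\gamma-\gamma)\phi_1^2 .
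\]
The Feynman--Kac formula for the successive derivatives of $w$ gives $|\partial_x^kw|\le C\delta$. Gronwall's inequality then bounds $\tilde X-X$.
\end{proof}

For a polynomial $Q$ in $\phi_1,\phi_2,\dots$, let $\av{Q}(s)=\Ee\,Q(s,X_s)$. By Proposition \ref{basic}, $\av{\phi_2^2}$ and $\av{\phi_2^3}$ are at least $c$. We define the \emph{cumulative demand} and the \emph{excess demand} by
\[
D=\av{\phi_1^2},\qquad e=D-\theta .
\]

These names come from the martingale form of the Parisi problem \cite{AMS,Mou}, which we use only as motivation. An agent holds the martingale $M_s=\phi_1(s,X_s)$ and controls its volatility. With $\varpi(s)=\int_s^S\gamma$, we have
\[
\int_0^S\gamma D\,ds=\varpi(0)M_0^2+\Ee\int_0^S\varpi\,d[M]_s .
\]
Thus, $\varpi$ is a price per unit of quadratic variation. The demand for it is $D'$, and the supply is $\theta'$. Following \cite{GS}, we differentiate the balance between them. The resulting formula is known in spin-glass theory \cite{SD,AC1}.

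\begin{pro}\label{price}
For each $Q$, there are polynomials $Q_1,Q_2$, independent of the data, such that
\begin{equation}\label{hier}
\av{Q}'=\av{Q_1}+\gamma\av{Q_2}\quad\text{a.e.}
\end{equation}
Moreover, $D'=\av{\phi_2^2}$ and, almost everywhere in $(0,S)$,
\begin{equation}\label{ef}
e''=2\av{\phi_2^3}(f-\gamma),\qquad\text{where}\quad f=\frac{\av{\phi_3^2}-\theta''}{2\av{\phi_2^3}} .
\end{equation}
\end{pro}
\begin{proof}
Apply It\^o's formula to $Q(s,X_s)$. For $Q=\phi_1^2$ and $Q=\phi_2^2$, \eqref{gen} gives $D'=\av{\phi_2^2}$ and $D''=\av{\phi_3^2}-2\gamma\av{\phi_2^3}$.
\end{proof}

The optimality conditions below are also known \cite{Tal2,AC1,JT2}.

\begin{pro}\label{opt}
Let $\gamma$ solve Problem \ref{P}, and let $\Sigma\subset[0,S]$ be the support of the probability measure with distribution function $\gamma$.
\begin{itemize}
\item[(i)] $\int_0^S(\tilde\gamma-\gamma)e\,ds\ge0$ for every admissible $\tilde\gamma$.
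\item[(ii)] $S\notin\Sigma$, and $0\in\Sigma$ if and only if $h=0$. We have $e=0$ on $\Sigma$ and $e'\le0$ on $\Sigma\setminus\{0\}$. The integral of $e$ between two points of $\Sigma$ is zero.
\item[(iii)] On each open interval contained in $\Sigma$, the price equation $\gamma=f$ holds, and $\gamma$ is smooth up to the endpoints. If $0$ is one of these endpoints, then $\xi''(0)>0$.
\end{itemize}
\end{pro}
\begin{proof}
The derivative of $\Par$ is $e/2$; this is reproved, independently of the present proposition, in Proposition \ref{MP}. Hence, (i) holds. Equivalently, every point of $\Sigma$ minimizes $G(s)=\int_s^Se$. Because $e(S)<0$, we have $S\notin\Sigma$. At the points of $\Sigma\setminus\{0\}$, the conditions $G'=0$ and $G''\ge0$ give $e=0$ and $e'\le0$. If $h\ne0$, then $e(0)>0$, so $0\notin\Sigma$.

If $h=0$, then $e(0)=0$. Suppose that $s_1=\min\Sigma>0$. On $(0,s_1)$, we have $\gamma=0$ and $e''=\av{\phi_3^2}-\theta''>0$, since $\theta$ is concave and $\phi_2$ is positive and integrable, hence not constant in $x$. As $e(s_1)=0$, this forces $e'(s_1)>0$, a contradiction.

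On an interval contained in $\Sigma$, $1/\xi''(\theta)=\theta'=D'$ is bounded, and \eqref{ef} gives $\gamma=f$ almost everywhere. Equality holds everywhere because $\gamma$ is monotone and $f$ is continuous. Smoothness follows by iterating \eqref{hier}.
\end{proof}

\section{Main Assumptions}\label{AS}

The second part of Theorem \ref{T2} concerns families of models indexed by an open set $\Lambda\subset\Rr^d$.

\begin{hyp}\label{A1}
Each $\xi_\lambda$ is a mixture, and $(\lambda,t)\mapsto\xi_\lambda(t)$ is real analytic near $\Lambda\times[0,1]$. The field $h_\lambda$ is real analytic, and it vanishes either everywhere or nowhere.
\end{hyp}

The other two hypotheses say that the Parisi measure has a fixed finite shape.

\begin{hyp}\label{A2}
For each $\lambda$, the support of $\mu_\lambda$ has finitely many connected components, and every nonzero endpoint of a component is an atom.
\end{hyp}

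\begin{hyp}\label{A3}
The number of components does not depend on $\lambda$. Neither does the list recording, from left to right, which of them are points and which are nondegenerate intervals.
\end{hyp}

\begin{rem}
These hypotheses allow finite-step and full replica symmetry breaking, and combinations of the two. We do not assume that the density is positive, that a stability inequality is strict, or that the support varies continuously. The SK model near $\beta=1$ shows that Assumption \ref{A3} cannot be dropped.
\end{rem}

Let $s_1<\dots<s_n$ be the nonzero endpoints of the components of $\Sigma$, and let $\kappa_j>0$ be the jump of $\gamma$ at $s_j$. Set $s_0=0$ and $s_{n+1}=S$. Each interval $I_j=(s_j,s_{j+1})$ is either a \emph{band}, contained in $\Sigma$, or a \emph{gap}, on which $\gamma$ is constant. A gap is \emph{free} if both its endpoints lie in $\Sigma$. By Proposition \ref{opt}, the remaining gaps are $I_n$, where $\gamma=1$, and, when $h\ne0$, $I_0$, where $\gamma=0$. This classification of the indices $j$ does not depend on $\lambda$.

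\section{Analyticity of the price}\label{ana}

Fix $T>0$. To data $z=(\alpha,g,h)\in L^\infty(0,T)^2\times\Rr$ with $\operatorname{ess\,inf}\alpha>0$, we associate
\[
\omega(\tau)=\int_0^\tau\alpha,\qquad S=\omega(T),\qquad \gamma=g\circ\omega^{-1}.
\]
Thus, $\omega$ is a clock, and $g$ is $\gamma$ read on that clock.

\begin{pro}\label{hol}
The maps $z\mapsto\Phi(0,h)\in\Rr$ and $z\mapsto\av{Q}\circ\omega\in W^{1,\infty}(0,T)$ are real analytic.
\end{pro}
\begin{proof}
We let $z$ vary in a small complex neighborhood of a real point. Then $\zeta(\tau,r)=\int_\tau^r\alpha$ satisfies $|\operatorname{Im}\zeta|\le\operatorname{Re}\zeta$ and $\operatorname{Re}\zeta\ge c(r-\tau)$ for $\tau<r$, with constants that depend on this point. So, the complex heat kernels satisfy
\begin{equation}\label{ker}
\|p_{\zeta(\tau,r)}\|_{L^1}\le C,\qquad \|p'_{\zeta(\tau,r)}\|_{L^1}\le C(r-\tau)^{-1/2}.
\end{equation}
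We use a consequence of Cauchy's formula: a locally bounded map into a space of functions with a supremum norm is holomorphic if all its point evaluations are.

Let $\mathcal X_k$ be the space of functions on $[0,T]\times\Rr$ whose $x$-derivatives up to order $k$ are bounded and continuous. For real $z$, \eqref{duh} shows that $v(\tau,x)=\phi_1(\omega(\tau),h+x)$ is the unique bounded solution of
\[
v(\tau)=p_{\zeta(\tau,T)}*\tanh(h+\cdot)+\frac12\int_\tau^T\alpha(r)g(r)\,p'_{\zeta(\tau,r)}*v(r)^2\,dr .
\]
By \eqref{ker}, the right-hand side is a holomorphic map of $(z,v)$ into $\mathcal X_k$. Its derivative in $v$ is a Volterra operator $V$ with $\|V^m\|\le C^m/\Gamma(1+m/2)$. Thus, $\Id-V$ is invertible, and the implicit function theorem extends $z\mapsto v\in\mathcal X_k$ holomorphically. The claim for $\Phi(0,h)$ follows from
\[
\Phi(0,h)=(p_S*\ell)(h)+\frac12\int_0^T\alpha(r)g(r)\,\big(p_{\omega(r)}*v(r)^2\big)(0)\,dr .
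\]

Next, fix $\tau$ and put $\psi=Q(v,v_x,\dots)(\tau,\cdot)$. Let $B_r$ be multiplication by $\alpha(r)g(r)v(r,\cdot)$. Let $P_{r,r'}$ and $P'_{r,r'}$ be convolution with $p_{\zeta(r,r')}$ and $p'_{\zeta(r,r')}$. Iterating Duhamel's formula for the Kolmogorov equation of $X$, we get, for real $z$,
\[
\av{Q}(\omega(\tau))=(P_{0,\tau}\psi)(0)+\sum_{m\ge1}\int_{0<r_1<\dots<r_m<\tau}\big(P_{0,r_1}B_{r_1}P'_{r_1,r_2}\cdots B_{r_m}P'_{r_m,\tau}\psi\big)(0)\,dr .
\]
The $m$th term is holomorphic in $z$ and bounded by $C^{m+1}/\Gamma(1+m/2)$, uniformly in $\tau$. Hence, $\av{Q}\circ\omega$ is analytic in the supremum norm. By \eqref{hier}, so is its derivative, $\alpha\,(\av{Q_1}\circ\omega+g\,\av{Q_2}\circ\omega)$.
\end{proof}

We now turn analyticity in the clock into analyticity in time. This device is known in parabolic theory as the parameter trick; see \cite{Ang}.

\begin{proof}[Proof of Theorem \ref{T2} -- part 1, analyticity of the density]
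Let $\gamma$ solve Problem \ref{P}, and let $J=[s_*-r,s_*+r]$ lie in the interior of $\Sigma$. Take a Lipschitz function $\chi$, supported in $J$, with $\chi(s_*)=1$. We use $T=S$ and the clock $\omega_\eta(\tau)=\tau+\eta\chi(\tau)$. Each $g\in C(J)$ is extended by $\gamma$ outside $J$. Let $f_{g,\eta}$ be the function in \eqref{ef} for these data, and define
\[
R(g,\eta)=f_{g,\eta}\circ\omega_\eta-g\in C(J).
\]
By Proposition \ref{hol}, $R$ is analytic near $(\gamma|_J,0)$. By the last estimate in Proposition \ref{basic}, $\|\partial_gR+\Id\|\le Cr$ at this point, with $C$ independent of small $r$. We choose $r$ so that $\partial_gR$ is invertible.

For small real $\eta$, the function $g_\eta=\gamma\circ\omega_\eta$ describes the same $\gamma$ on another clock. Therefore, $R(g_\eta,\eta)=0$ by Proposition \ref{opt}(iii). Since $\eta\mapsto g_\eta\in C(J)$ is continuous, it coincides with the analytic branch given by the implicit function theorem. So, $g_\eta(s_*)=\gamma(s_*+\eta)$ is analytic in $\eta$. Composing with $\xi'$ gives the claim.
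\end{proof}

In the rest of this section, Assumptions \ref{A1}--\ref{A3} hold. We take as unknown
\[
u=\big((s_j)_{1\le j\le n},\ (m_j)_{I_j\text{ free gap}},\ (g_j)_{I_j\text{ band}}\big),\qquad s_j,m_j\in\Rr,\quad g_j\in C([j,j+1]),
\]
and denote the Banach space of such $u$ by $\mathcal U$. Let $T=n+1$, and let $\omega$ be the piecewise affine clock with $\omega(j)=s_j$, where $s_0=0$ and $s_{n+1}=\xi_\lambda'(1)$. On $(j,j+1)$, we let $g$ be $g_j$ for a band, $m_j$ for a free gap, and the prescribed value $0$ or $1$ otherwise. This determines $\gamma$, $e$, and $f$. We define $\Res(u,\lambda)\in\mathcal U$ by
\[
\Res(u,\lambda)=\Big(\big(e(s_j)\big)_{1\le j\le n},\ \Big(\int_{I_j}e\,ds\Big)_{I_j\text{ free gap}},\ \big(f\circ\omega-g_j\big)_{I_j\text{ band}}\Big).
\]
Let $u(\lambda)$ represent the solution of Problem \ref{P}. By Proposition \ref{opt}, $\Res(u(\lambda),\lambda)=0$.

\begin{pro}\label{fred}
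The map $\Res$ is real analytic near each point $(u(\lambda),\lambda)$, and $\partial_u\Res+\Id$ is compact there.
\end{pro}
\begin{proof}
The function $\theta_\lambda(s)$ is jointly analytic wherever $\xi_\lambda''(\theta_\lambda(s))>0$. This includes all $s>0$ and, by Proposition \ref{opt}(iii), the closure of each band. On gaps, we only need $\int_0^s\theta=s\theta(s)-\xi(\theta(s))$ at the endpoints, which are positive or fixed at $0$. Hence, Proposition \ref{hol} gives analyticity. It also shows that $f\circ\omega$ is analytic with values in $W^{1,\infty}(j,j+1)$ for each band. This space embeds compactly in $C([j,j+1])$, and the other components of $\Res$ have finite-dimensional range.
\end{proof}

\begin{pro}\label{cont}
The map $\lambda\mapsto u(\lambda)\in\mathcal U$ is continuous.
\end{pro}
\begin{proof}
Let $\lambda_k\to\lambda$. The Parisi functional is jointly continuous in $(\lambda,\mu)$ and has a unique minimizer. Thus, $\mu_{\lambda_k}\to\mu_\lambda$ weakly, and $\gamma_{\lambda_k}\to\gamma_\lambda$ at continuity points. Along a subsequence, $s_j(\lambda_k)\to\bar s_j$ for each $j$.

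On every $I_j(\lambda_k)$, the function $\gamma_{\lambda_k}$ is constant or equal to $f$. By \eqref{hier}, its Lipschitz constant on this interval is bounded uniformly in $k$, away from $s=0$. Hence, $\gamma_\lambda$ is continuous on $(0,S)\setminus\{\bar s_1,\dots,\bar s_n\}$. But it jumps at the $n$ distinct points $s_j(\lambda)$. Therefore, $\bar s_j=s_j(\lambda)$, and the values $m_j$ converge too. If $I_0$ is a band, then $\xi_\lambda''(0)>0$, so the Lipschitz bound holds up to $s=0$. Thus, the functions $g_j$ are equi-Lipschitz and converge uniformly.
\end{proof}

\section{Monotonicity}\label{mono}

It remains to show that $\partial_u\Res$ is injective. In \cite{GS}, monotonicity excludes two distinct equilibria. We need a quantitative form, which also excludes infinitesimal deformations of one equilibrium. Its proof refines the stochastic-control proof of strict convexity in \cite{AC2,JT1}. Set
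\[
\mathcal B(\tilde\gamma,\gamma)=\Par(\tilde\gamma)-\Par(\gamma)-\frac12\int_0^S(\tilde\gamma-\gamma)e\,ds,
\]
where $e$ corresponds to $\gamma$.

\begin{pro}\label{MP}
Let $\gamma,\tilde\gamma$ be real functions bounded by $K$, and let $\delta=\|\tilde\gamma-\gamma\|_{L^1}$. Let $\Pi(s)=\int_s^S(\tilde\gamma-\gamma)$ be the difference of the prices. Then
\begin{equation}\label{breg}
c\int_0^S\Pi^2\,ds-C\delta^2\|\tilde\gamma^-\|_\infty\le\mathcal B(\tilde\gamma,\gamma)\le C\delta^2 .
\end{equation}
In particular, if $\gamma\ge0$, then
\begin{equation}\label{mon}
\int_0^S(\tilde\gamma-\gamma)(\tilde D-D)\,ds\ge c\int_0^S\Pi^2\,ds-C\delta^2\|\tilde\gamma^-\|_\infty .
\end{equation}
\end{pro}
\begin{proof}
Let $M_s=\phi_1(s,X_s)$ and $Y_s=h+\int_0^s\tilde\gamma M\,dr+W_s$. It\^o's formula gives
\[
\tilde\Phi(0,h)=\Ee\,\ell(Y_S)-\frac12\int_0^S\tilde\gamma D\,ds+E,\qquad E=\frac12\int_0^S\tilde\gamma\,\Ee\big(M_s-\tilde\phi_1(s,Y_s)\big)^2ds .
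\]
When $\tilde\gamma=\gamma$, this holds with $Y=X$ and $E=0$. Put $\Delta=Y_S-X_S=\int_0^S(\tilde\gamma-\gamma)M\,ds$. Because $M$ is a martingale and $M_S=\ell'(X_S)$, we have $\Ee[\ell'(X_S)\Delta]=\int_0^S(\tilde\gamma-\gamma)D\,ds$. Subtracting the two identities, we obtain
\[
\mathcal B(\tilde\gamma,\gamma)=\Ee\big[\ell(X_S+\Delta)-\ell(X_S)-\ell'(X_S)\Delta\big]+E .
\]
Since $|Y-X|\le\delta$, Proposition \ref{basic} gives $|M_s-\tilde\phi_1(s,Y_s)|\le C\delta$. Thus, $-C\delta^2\|\tilde\gamma^-\|_\infty\le E\le C\delta^2$. The expectation in the last display lies between $c\,\Ee[\Delta^2\cosh^{-2}X_S]$ and $\delta^2/2$.

To remove the weight, we integrate by parts:
\[
\Delta=\Pi(0)M_0+\int_0^S\Pi(s)\,\phi_2(s,X_s)\,dW_s .
\]
Let $V=\Pi(0)^2M_0^2+\int_0^S\Pi^2$. It\^o's isometry and the Burkholder--Davis--Gundy inequality give $\Ee\Delta^2\ge cV$ and $\Ee\Delta^4\le CV^2$. By H\"older's inequality,
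\[
cV\le\Ee\Delta^2\le\big(\Ee[\Delta^2\cosh^{-2}X_S]\big)^{1/2}(\Ee\Delta^4)^{1/4}(\Ee\cosh^4X_S)^{1/4}.
\]
The last factor is bounded, so $\Ee[\Delta^2\cosh^{-2}X_S]\ge cV$. This proves \eqref{breg}. The left-hand side of \eqref{mon} equals $2\mathcal B(\tilde\gamma,\gamma)+2\mathcal B(\gamma,\tilde\gamma)$, so \eqref{mon} follows.
\end{proof}

\begin{pro}\label{inj}
Under Assumptions \ref{A1}--\ref{A3}, $\partial_u\Res(u(\lambda),\lambda)$ is injective.
\end{pro}
\begin{proof}
Fix $\lambda$, and let $\dot u=((\dot s_j),(\dot m_j),(\dot g_j))$ be in the kernel. For small $\epsilon>0$, we mark with $\epsilon$ the objects associated with $u(\lambda)+\epsilon\dot u$. Thus, $\omega_\epsilon=\omega+\epsilon\dot\omega$, $\gamma_\epsilon\ge-C\epsilon$, and all components of $\Res$ are $o(\epsilon)$.

First, we differentiate $\gamma_\epsilon$. On $I_j\cap I_j^\epsilon$, the quotient $(\gamma_\epsilon-\gamma)/\epsilon$ is bounded and converges pointwise to a function $\dot\gamma$. This function is $\dot m_j$ on a free gap and $0$ on the other gaps. On a band, where $\gamma$ is smooth,
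\[
\dot\gamma\circ\omega=\dot g_j-(\gamma'\circ\omega)\,\dot\omega .
\]
Between $s_j$ and $s_j+\epsilon\dot s_j$, we have $\gamma_\epsilon-\gamma=-\kappa_j\operatorname{sign}\dot s_j+O(\epsilon)$. Hence, $\|\gamma_\epsilon-\gamma\|_{L^1}=O(\epsilon)$ and, weakly as measures,
\[
\frac{\gamma_\epsilon-\gamma}{\epsilon}\,ds\rightharpoonup\nu=\dot\gamma\,ds-\sum_{j=1}^n\kappa_j\dot s_j\,\delta_{s_j}.
\]

Next, we differentiate the demand. By Proposition \ref{hol}, $D_\epsilon\circ\omega_\epsilon$ is differentiable in $\epsilon$ in the supremum norm. So is $D\circ\omega_\epsilon$ at $\epsilon=0$, because $D\in C^1([0,S])$. Therefore, $(e_\epsilon-e)/\epsilon=(D_\epsilon-D)/\epsilon$ converges uniformly to a continuous function $\dot D$. Dividing \eqref{mon} by $\epsilon^2$, we get in the limit
\begin{equation}\label{lin}
\int\dot D\,d\nu\ge c\int_0^S\nu((s,S])^2\,ds .
\end{equation}

Now, we use the three components of $\Res$.
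\begin{itemize}
\item From $e_\epsilon(s_j+\epsilon\dot s_j)=o(\epsilon)$, we get $\dot D(s_j)=-e'(s_j)\dot s_j$.
\item On a free gap, $\int_{I_j^\epsilon}e_\epsilon=o(\epsilon)$. Also, $\int_{I_j^\epsilon}e=O(\epsilon^2)$, since $e$ vanishes at the moving endpoints. Thus, $\int_{I_j}\dot D=0$.
\item On a band $I_j^\epsilon$, \eqref{ef} gives $e_\epsilon''=o(\epsilon)$ uniformly. Moreover, $e_\epsilon=o(\epsilon)$ at both endpoints. If one of them is $0$, this holds because $h=0$, so that $e_\epsilon(0)=0$ by symmetry. Thus, $e_\epsilon=o(\epsilon)$ on $I_j^\epsilon$, and $\dot D=0$ on $I_j$.
\end{itemize}
Consequently, only the atoms of $\nu$ contribute to the left-hand side of \eqref{lin}. By Proposition \ref{opt}(ii),
\[
\int\dot D\,d\nu=\sum_{j=1}^n\kappa_j\,e'(s_j)\,\dot s_j^2\le0 .
\]
So, $\nu=0$ on $(0,S]$. Since $\kappa_j>0$, every $\dot s_j$ vanishes. Then $\dot\omega=0$, and $\dot\gamma=0$ gives $\dot m_j=0$ and $\dot g_j=0$.
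\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} -- part 2, dependence on parameters]
By Propositions \ref{fred} and \ref{inj} and the Fredholm alternative, $\partial_u\Res$ is invertible. Hence, near each $(u(\lambda_0),\lambda_0)$, the zeros of $\Res$ form an analytic graph over $\lambda$. By Proposition \ref{cont}, $u(\lambda)$ lies on this graph, so it is analytic. This gives the analyticity of the endpoints $\theta_\lambda(s_j)$ and of the masses of the atoms. The term $\Phi(0,h)$ is analytic by Proposition \ref{hol}, and $\int\theta\gamma$ is analytic as in the proof of Proposition \ref{fred}. Therefore, so is $F$.

For joint analyticity, take a band $I_j$, a point $\tau_*\in(j,j+1)$, and a Lipschitz $\chi$ supported in $[j,j+1]$ with $\chi(\tau_*)=1$. In the definition of $\Res$, replace the clock by $\omega(\tau+\eta\chi(\tau))$. The new map is analytic in $(u,\lambda,\eta)$, and its derivative in $u$ is unchanged at $\eta=0$. The minimizer, read on the new clock, is a zero that depends continuously on $(\lambda,\eta)$, hence analytically. Evaluating its component $g_j$ at $\tau_*$, we see that
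\[
\gamma_\lambda\big(s_j(\lambda)+(s_{j+1}(\lambda)-s_j(\lambda))(\tau_*-j+\eta)\big)
\]
is analytic in $(\lambda,\eta)$. An analytic change of variables finishes the proof.
\end{proof}

\section{The Sherrington--Kirkpatrick model}\label{SK}

In this section, $S=\beta^2$ and $\theta(s)=s/\beta^2$.

\subsection{Zero field}

\begin{proof}[Proof of Theorem \ref{T1} -- part (a)]
By (L), Assumptions \ref{A1}--\ref{A3} hold with $\lambda=\beta\in(1,\infty)$ and $h=0$. Thus, Theorem \ref{T2} gives all the analyticity statements for $\beta>1$. For $\beta\le1$, we have $F(\beta,0)=\log2+\beta^2/4$. If $F(\cdot,0)$ were analytic at $1$, this formula would hold for all $\beta$. That is impossible, because $\Ee\max H_N\le N\beta\sqrt{\log2}$, so $F$ grows at most linearly.
\end{proof}

\subsection{Small field}

Fix $\beta>1$; constants may now depend on $\beta$. The symbols $\gamma,\Phi,\phi_k,X,e$ refer to the zero-field minimizer, and $\Par_h$ is the functional with field $h$. By (L), $e=0$ on $[0,\beta^2q_\beta]$. In particular, $D'(0)=\theta'$, that is,
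\[
A:=\phi_2(0,0)=1/\beta .
\]

\begin{pro}\label{slope}
As $s\to0$, $\gamma(s)=\gamma_1s+O(s^2)$, where $\gamma_1=\rho_\beta(0)/\beta^2>0$.
\end{pro}
\begin{proof}
Near $0$, the function $\gamma=\av{\phi_3^2}/(2\av{\phi_2^3})$ is smooth. By symmetry, $\phi_3(s,0)=0$. Thus, $\gamma(0)=0$, and It\^o's formula gives $\gamma_1=\phi_4(0,0)^2/(2A^3)$.

To see that $\phi_4(0,0)\ne0$, start the diffusion at $x>0$ and stop it when it hits $0$. Since $\gamma\phi_2\ge0$ and $\ell'''<0$ on $(0,\infty)$, \eqref{gen} gives
\[
-\phi_3(0,x)\ge\Ee\big[-\ell'''(X_S);\ X>0\text{ on }[0,S]\big].
\]
On $(0,\infty)$, the drift lies in $[0,1]$. So, if $x+W$ stays positive and $x+W_S\in[1,2]$, then $X$ stays positive and $X_S\in[1,2+S]$. By the reflection principle, this event has probability at least $cx$ for small $x$. Hence, $\phi_4(0,0)<0$.
\end{proof}

Our trial function is $\gamma^a=\gamma\,\mathbf 1_{[a,S]}$, which is admissible. For it, the solution of \eqref{pde} equals $\Phi$ on $[a,S]$, and the diffusion equals $h+W$ on $[0,a]$. We choose $a$ so that the field compensates for the missing drift:
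\begin{equation}\label{ah}
h^2=\tfrac23\gamma_1Aa^3 .
\end{equation}

\begin{pro}\label{cmp}
Let $\psi$ be even, with its first four derivatives bounded by $L$. As $a\to0$, with errors depending only on $\beta$ and $L$,
\begin{equation}\label{c1}
\Ee\psi(X_a)-\Ee\psi(W_a)=\tfrac13\gamma_1A\,\psi''(0)\,a^3+O(a^4).
\end{equation}
If \eqref{ah} holds, then
\begin{equation}\label{c2}
\Ee\psi(h+W_a)-\Ee\psi(X_a)=O(a^4).
\end{equation}
\end{pro}
\begin{proof}
Let $\psi_s=p_{a-s}*\psi$. By It\^o's formula, the left-hand side of \eqref{c1} is
\[
\int_0^a\gamma(s)\,\Ee[\phi_1(s,X_s)\psi_s'(X_s)]\,ds .
\]
Both factors in the expectation are odd, so their product at $x$ is $(A\psi''(0)+O(a))x^2+O(x^4)$. Since $|X_s-W_s|\le Cs^2$, we have $\Ee X_s^2=s+O(s^2)$ and $\Ee X_s^4=O(s^2)$. Now, Proposition \ref{slope} gives \eqref{c1}. Because $\psi_0$ is even,
\[
\Ee\psi(h+W_a)-\Ee\psi(W_a)=\tfrac12h^2\psi''(0)+O(h^2a+h^4).
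\]
Together with \eqref{ah} and \eqref{c1}, this gives \eqref{c2}.
\end{proof}

\begin{pro}\label{trial}
If \eqref{ah} holds, then
\[
\Par_h(\gamma^a)=F(\beta,0)+\tfrac12Ah^2-\tfrac1{10}\gamma_1^2A^3a^5+O(a^6).
\]
\end{pro}
\begin{proof}
We have $\Par_h(\gamma^a)=\log2+\Ee\Phi(a,h+W_a)-\frac12\int_a^S\theta\gamma$. By \eqref{pde}, the identity $\theta(a)=\Ee\phi_1(a,X_a)^2$, and \eqref{c1},
\[
\frac{d}{da}\Par_0(\gamma^a)=\frac{\gamma(a)}2\big(\Ee\phi_1(a,X_a)^2-\Ee\phi_1(a,W_a)^2\big)=\tfrac13\gamma_1^2A^3a^4+O(a^5).
\]
Thus, $\Par_0(\gamma^a)=F(\beta,0)+\frac1{15}\gamma_1^2A^3a^5+O(a^6)$. By evenness,
\[
\Par_h(\gamma^a)-\Par_0(\gamma^a)=\tfrac12h^2\,\Ee\phi_2(a,W_a)+O(h^4).
\]
Moreover, \eqref{c1} and \eqref{gen} give
\[
\Ee\phi_2(a,W_a)=\av{\phi_2}(a)+O(a^3)=A-\int_0^a\gamma\av{\phi_2^2}\,ds+O(a^3)=A-\tfrac12\gamma_1A^2a^2+O(a^3).
\]
Using \eqref{ah}, the total coefficient of $\gamma_1^2A^3a^5$ is $\frac1{15}-\frac16=-\frac1{10}$.
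\end{proof}

Finally, we show that the trial price almost clears the market. By monotonicity, it is then almost optimal.

\begin{proof}[Proof of Theorem \ref{T1} -- part (b)]
Let $e^a$ be the excess demand for $\gamma^a$ and the field $h$, with $a$ given by \eqref{ah}. For $s\in[a,S]$ and $k=1,2$, consider
\[
\psi(x)=\Ee[\phi_k(s,X_s)^2\mid X_a=x].
\]
These functions are even. Their derivatives are bounded uniformly in $a$ and $s$, because the drift has bounded derivatives. By \eqref{c2} and the identity $D'=\av{\phi_2^2}$, the function $r=e^a-e$ satisfies $|r|+|r'|\le Ca^4$ on $[a,S]$. We extend $r$ to $[0,a]$ by its tangent line at $a$, so this bound holds on $[0,S]$. On $[0,a]$, we have $e=0$, and $e^a$ is convex by \eqref{ef}. Hence,
\[
e^a\ge e+r\ \text{ on }[0,a],\qquad e^a=e+r\ \text{ on }[a,S].
\]

Let $\tilde\gamma$ be admissible, and put $\Pi(s)=\int_s^S(\tilde\gamma-\gamma^a)$. On $[0,a]$, $\tilde\gamma-\gamma^a\ge0$ and $e=0$. Therefore,
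\begin{align*}
\int_0^S(\tilde\gamma-\gamma^a)e^a\,ds
&\ge\int_0^S(\tilde\gamma-\gamma)e\,ds+\Pi(0)r(0)+\int_0^S\Pi r'\,ds\\
&\ge-Ca^4\|\Pi\|_\infty ,
\end{align*}
where we used Proposition \ref{opt}(i). Since $|\Pi'|\le1$ and $\Pi(S)=0$, we have $\|\Pi\|_\infty^3\le3\int_0^S\Pi^2$. Thus, \eqref{breg} yields
\[
\Par_h(\tilde\gamma)-\Par_h(\gamma^a)\ge c\|\Pi\|_\infty^3-Ca^4\|\Pi\|_\infty\ge-Ca^6 .
\]
Consequently, $F(\beta,h)=\Par_h(\gamma^a)+O(a^6)$. By \eqref{ah}, $a^6=O(h^4)$ and
\[
\gamma_1^2A^3a^5=(3/2)^{5/3}\gamma_1^{1/3}A^{4/3}|h|^{10/3}.
\]
The theorem follows from Proposition \ref{trial}, with $A=1/\beta$ and $\gamma_1=\rho_\beta(0)/\beta^2$.
\end{proof}

\section{Conclusions and extensions}

In zero field, the SK model has exactly one transition in temperature. At each lower temperature, its free energy fails to be $C^4$ in the field at $h=0$. For general mixtures, Theorem \ref{T2} reduces the location of phase transitions to a question about the shape of the Parisi measure.

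For example, consider an open set of SK parameters $(\beta,h)$ with $h\ne0$ on which the support is a nondegenerate interval with an atom at each end. This is the shape predicted in the spin-glass phase; see \cite{Lop2} for the Parisi measure in a field. On any such set, Theorem \ref{T2} shows that $F$ is jointly analytic.

We have not proved that the support has finitely many components for every mixture, and our argument says nothing at parameters where its shape changes. In particular, we leave open whether the expansion of $F(\beta,0)$ as $\beta\downarrow1$ converges; the computations in \cite{CR} suggest that it does not.

\end{document}
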